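\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Ex}[thm]{Example}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\dfn#1{{\em #1}}

\title[Generic contact forms and open books]{Closed orbits, open books\\ and generic contact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that on every closed contact 3--manifold a $C^\infty$ open and dense set of contact forms is supported by an open book decomposition. Thus a generic Reeb flow has an embedded global surface of section whose boundary components are all oriented by the flow. To prove this we show that a null-homologous link of closed Reeb orbits is the binding of a supporting open book as soon as it is well distributed, and that generic Reeb flows have such links. It also follows that every Anosov contact form is supported by an open book with connected binding, and that almost every closed geodesic on a hyperbolic surface with null-homologous lift to the unit tangent bundle lifts to a fibered knot.
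\end{abstract}

\maketitle

\section{Introduction}

Giroux \cite{Giroux} proved that every contact structure on a closed 3--manifold is supported by an open book decomposition. His theorem produces a contact form together with the open book, and the Reeb flow of this form is tangent to the binding and transverse to the pages. It says nothing about a contact form that is given in advance. For dynamics this is a serious restriction, since forms defining the same contact structure can have entirely different Reeb flows. So one would like to know which contact \emph{forms} are supported by open books. Not all of them are, and to our knowledge it has been an open problem whether a generic one is.

In this paper we show that it is. Most of the work goes into a criterion for a link of closed orbits to be a binding, and into a study of the homology classes of closed orbits. The criterion also applies to some flows that are far from generic. We describe its consequences first.

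\subsection{Generic contact forms}
Throughout, $M$ is a closed connected 3--manifold and contact structures are cooriented. A contact form $\lambda$ is \dfn{supported} by an open book if the binding, oriented as the boundary of a page, is a union of closed Reeb orbits with their flow orientation, and $d\lambda$ is a positive area form on the interior of each page.

Hofer, Wysocki and Zehnder \cite{HWZ} found such open books, with disk pages, for dynamically convex forms on $S^3$. On a general manifold weaker structures have been found. Colin, Dehornoy and Rechtman \cite{CDR} showed that every nondegenerate form is carried by a broken book. Colin, Dehornoy, Hryniewicz and Rechtman \cite{CDHR}, and independently Contreras and Mazzucchelli \cite{CM}, showed that a generic Reeb flow has a Birkhoff section. The boundary of such a section may cover an orbit several times and may run against the flow. Colin, Hryniewicz and Rechtman \cite{CHR} then removed the multiple covers and obtained embedded sections. What remains is the orientation of the boundary, and this is what ties the open book to the contact structure.

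\begin{thm}\label{thm:main}
Let $\xi$ be a contact structure on $M$. There is a $C^\infty$ open and dense set of contact forms for $\xi$, each of which is supported by an open book decomposition whose pages are global surfaces of section for the Reeb flow.
\end{thm}

This theorem is proven in Section~\ref{sec:proof}.

\begin{rem}
The conclusion fails for some nondegenerate forms, see Example~\ref{ex:lens}. We do not characterize the exceptional forms.
\end{rem}

\begin{rem}
A binding is null-homologous. So the forms in Theorem~\ref{thm:main} satisfy the strong Weinstein conjecture of \cite{ACH}, whatever the Euler class of $\xi$ may be.
\end{rem}

\subsection{Anosov flows and closed geodesics}
Fried \cite{Fried} constructed Birkhoff sections for transitive Anosov flows, and Asaoka, Bonatti and Marty \cite{ABM} constructed ones with positive boundary for a class of flows that includes Anosov Reeb flows. Our method gives an open book whose binding is a single orbit.

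\begin{thm}\label{thm:anosov}
Every contact form on $M$ with Anosov Reeb flow is supported by an open book decomposition with connected binding.
\end{thm}

In constant curvature nearly every orbit that could be such a binding is one.

\begin{thm}\label{thm:geodesic}
Let $\Sigma$ be a closed oriented hyperbolic surface of genus $g$ and let $\epsilon>0$. Consider the primitive oriented closed geodesics of length at most $\ell$ whose lifts to $T^1\Sigma$ are null-homologous. As $\ell\to\infty$, the proportion of these geodesics $c$ with the following property tends to $1$: the lift of $c$ is the binding of an open book that supports the Liouville form, and the genus $G$ of the page satisfies
\[
\left|\frac{16\pi^2(g-1)\,G}{\operatorname{length}(c)^2}-1\right|<\epsilon.
\]
\end{thm}

Both results are established in Section~\ref{sec:applications}.

\subsection{Equidistributed links}
Let $\lambda$ be a contact form with Reeb field $R$. Set $V=\int_M\lambda\wedge d\lambda$ and let $\mu_\lambda$ be the probability measure $\lambda\wedge d\lambda/V$. A \dfn{Reeb link} $L$ is a non-empty finite union of distinct simple closed orbits, oriented by $R$. We write $T(L)$ for the sum of their periods and $\mu_L$ for the probability measure $dt/T(L)$ on $L$. Null-homologous always means null-homologous over $\Z$. Here is our criterion. It requires no genericity.

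\begin{thm}\label{thm:criterion}
Let $\lambda$ be any contact form on $M$ and let $L_n$ be null-homologous Reeb links such that $\mu_{L_n}\to\mu_\lambda$ weakly. Then $T(L_n)\to\infty$, and for large $n$ the link $L_n$ is the binding of an open book $(L_n,\pi_n)$, with $\pi_n\colon M\setminus L_n\to\R/\Z$, that supports $\lambda$. Moreover
\[
\sup_{M\setminus L_n}\left|\frac{d\pi_n(R)}{T(L_n)}-\frac1V\right|\to0
\qquad\text{and}\qquad
\frac{\chi(S_n)}{T(L_n)^2}\to-\frac1V,
\]
where $S_n$ is a page.
\end{thm}

The reason behind this is that the linking of an orbit with $\mu_\lambda$, in the sense of Arnold \cite{Arnold}, is proportional to its action and so is positive. See \cite{BHS} for this relation, which is also used together with equidistribution in \cite{CDHR}. The idea of turning a positive linking form into a fibration is due to Ghys \cite{Ghys}, who applied it to right-handed flows, and quadratic growth of the genus for those flows is in \cite{DR}. We make no assumption about the linking of pairs of orbits. Instead we show that the linking form of $L_n$ is positive on $R$ at every point, including points arbitrarily close to $L_n$.

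Irie \cite{Irie} proved that for a generic form $\mu_\lambda$ is a limit of \emph{weighted} sums of closed orbits. Two things prevent us from applying Theorem~\ref{thm:criterion} to these sums. First, they need not be null-homologous, and their classes cannot be corrected if the classes of all closed orbits lie on one side of a hyperplane. In Section~\ref{sec:homology} we show that for a generic form these classes positively span a linear subspace. Results of this kind for annulus maps are in \cite{AZT,LCT}. Second, the weights have to be removed. Trading a multiple binding component for a curve that runs along it several times is how rational open books are resolved in \cite{BEV}. There the new curve is a cable and the contact form is allowed to change. We need it to be an orbit of the given flow, so as in \cite{CHR} we find it near a homoclinic orbit.

\section{Open books and Reeb flows}\label{sec:prelim}

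We orient $M$ by $\lambda\wedge d\lambda$ and denote the Reeb flow by $\varphi^t$. For any 1--form $\alpha$ we have $\alpha\wedge d\lambda=\alpha(R)\,\lambda\wedge d\lambda$. In particular
\begin{equation}\label{eq:flux}
\int_M\eta(R)\,d\mu_\lambda=0\qquad\text{whenever } d\eta=0.
\end{equation}

\subsection{Supporting open books}
An \dfn{open book} is a pair $(L,\pi)$ where $L$ is an oriented link and $\pi\colon M\setminus L\to\R/\Z$ is a fibration. We require each component of $L$ to have a neighborhood with positively oriented coordinates $(t,z)\in S^1\times D^2$ in which the component is $\{z=0\}$, oriented by $t$, and $\pi=\frac1{2\pi}\arg z$. It supports $\lambda$ exactly when $L$ is a Reeb link and $d\pi(R)>0$. We say that it supports $\lambda$ \dfn{uniformly} if in addition $\inf d\pi(R)>0$. In that case orbits return to each page in bounded time, so the pages are global surfaces of section.

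\begin{lem}\label{lem:open}
Suppose $(L,\pi)$ supports $\lambda$ uniformly and the components of $L$ are nondegenerate. Then every contact form sufficiently $C^\infty$ close to $\lambda$ is uniformly supported by an open book.
\end{lem}

\begin{proof}
By nondegeneracy the Reeb field $R'$ of a nearby form has a link of closed orbits $L'$ close to $L$. Choose a diffeomorphism $\Phi$ that is $C^\infty$ close to the identity and takes $L$ to $L'$. The vector field $Y=\Phi^*R'-R$ is $C^1$ small and tangent to $L$. Near $L$ its $z$--component is therefore at most $C\|Y\|_{C^1}|z|$, while $|d\pi|\leq C/|z|$. So $d\pi(Y)$ is uniformly small on $M\setminus L$, and $(L',\pi\circ\Phi^{-1})$ is the desired open book.
\end{proof}

\begin{Ex}\label{ex:lens}
Let $p>1$, let $q$ be prime to $p$, and let $\zeta=e^{2\pi i/p}$. Take the quotient of an irrational ellipsoid in $\C^2$ by $(z_1,z_2)\mapsto(\zeta z_1,\zeta^qz_2)$. The standard contact form descends and is nondegenerate. It has exactly two simple closed orbits $\gamma_1$ and $\gamma_2$. Each generates $H_1=\Z/p$, and $[\gamma_1]=q[\gamma_2]$. If $q\not\equiv-1 \pmod p$ then there is no null-homologous Reeb link, and hence no supporting open book.
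\end{Ex}

\subsection{Generic properties}
A \dfn{Birkhoff section} is an immersed compact surface with the following properties. Its boundary covers closed orbits. Its interior $S$ is embedded in the complement of these orbits and is transverse to $R$. Every orbit meets the surface in bounded forward and backward time. The first return map is then a diffeomorphism of $S$.

\begin{thm}\label{thm:generic}
A $C^\infty$ residual set of contact forms for $\xi$ has the following properties.
\begin{enumerate}
\item[(G1)] All closed orbits and their iterates are nondegenerate. In particular each closed orbit is elliptic or hyperbolic.
\item[(G2)] The measure $\mu_\lambda$ is a weak limit of finite convex combinations of the measures $\mu_\gamma$ of closed orbits.
\item[(G3)] The Reeb flow has a Birkhoff section.
\item[(G4)] Each branch of the stable and unstable manifolds of each hyperbolic closed orbit contains a transverse homoclinic orbit.
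\item[(G5)] Every neighborhood of an elliptic closed orbit contains a hyperbolic closed orbit.
\end{enumerate}
\end{thm}

All of this is known. Property (G1) is standard, (G2) is the main theorem of \cite{Irie}, (G3) is proven in \cite{CDHR,CM}, and (G4) is proven in \cite{CHR}. Property (G5) is classical, {\em cf.\ }\cite{Zehnder}. Indeed, for a generic form the return map of each elliptic orbit has non-zero twist, so by Moser's theorem it has invariant twist annuli arbitrarily close to the orbit. The Poincar\'e--Birkhoff theorem and (G1) then give periodic points of index $-1$ in these annuli, and such points are hyperbolic.

We also use the following standard consequence of the shadowing lemma, see \cite{KH}.

\begin{lem}\label{lem:shadow}
Let $\gamma_1,\ldots,\gamma_m$ be distinct hyperbolic closed orbits such that there is a transverse connecting orbit from $\gamma_j$ to $\gamma_{j+1}$ for each $j\in\Z/m$. (For $m=1$ this means a transverse homoclinic orbit.) Then there is a class $h\in H_1(M;\Z)$ and, for all sufficiently large integers $n_1,\ldots,n_m$, a simple hyperbolic closed orbit $\gamma=\gamma(n_1,\ldots,n_m)$ such that
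\[
[\gamma]=\sum n_j[\gamma_j]+h
\qquad\text{and}\qquad
\int_\gamma f\,dt=\sum n_j\int_{\gamma_j}f\,dt+o\Big(\sum n_j\Big)
\]
for every continuous function $f$. \qed
\end{lem}

The orbit $\gamma$ follows $\gamma_1$ for $n_1$ periods, then the first connecting orbit, then $\gamma_2$ for $n_2$ periods, and so on. It is simple because it follows each connecting orbit exactly once.

\section{Fibering equidistributed links}\label{sec:fiber}

In this section we prove Theorem~\ref{thm:criterion}. We will build $d\pi_n$ from two pieces. One is an angular form supported in a thin tube about $L_n$, and it is small on $R$. The other is a smooth form that is close to $T(L_n)\lambda/V$. The tube will generally overlap itself many times, so it is important that the estimates below do not depend on the link. The letter $C$ denotes constants that depend only on $\lambda$ and on the auxiliary choices made next.

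\subsection{Tubes about Reeb links}
Fix a Riemannian metric on $M$ in which $R$ is a unit vector orthogonal to $\xi$. Orient $\xi$ by $d\lambda$ and fix a metric connection on it. Given $y\in M$ and an oriented linear isometry $e\colon\C\to\xi_y$, let $e_t$ be the parallel transport of $e$ along the orbit $\varphi^t(y)$ and set
\[
F_e(t,z)=\exp_{\varphi^t(y)}(e_tz).
\]
The derivative of $F_e$ at the origin is an orientation preserving isometry, and the frames $e$ form a compact manifold. So there is a $\delta>0$ such that each $F_e$ embeds $[-\delta,\delta]\times\{|z|\leq\delta\}$ in $M$, with bounds on the first two derivatives of $F_e$ and its inverse that are independent of $e$. Write $z=re^{i\theta}$. Since $F_e(t,0)=\varphi^t(y)$ we have $F_e^*R=\partial_t+O(r)$, and therefore
\begin{equation}\label{eq:angular}
|d\theta(F_e^*R)|\leq C.
\end{equation}

Now let $L$ be a Reeb link and write $T=T(L)$. Let $N$ be the disk bundle $\{(y,v)\mid y\in L,\ v\in\xi_y,\ |v|<\delta\}$ and let $E\colon N\to M$ be the map $(y,v)\mapsto\exp_y(v)$. The manifold $N$ has charts $(t,z)$ in which $E=F_e$, so $E$ is an orientation preserving local diffeomorphism. These charts differ by translations in $t$ and constant rotations in $z$. Hence the forms $d\theta$ fit together to give a closed 1--form $\psi$ on the complement of the zero section.

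Fix a smooth function $\rho\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $0<\epsilon<\delta/2$ set
\[
a=\frac1{2\pi}\rho(r/\epsilon)\,\psi
\qquad\text{and}\qquad
\tau=-da=-\frac{1}{2\pi\epsilon}\rho'(r/\epsilon)\,dr\wedge\psi.
\]
The form $\tau$ extends by zero over the zero section. It is closed, has integral $1$ on each disk fiber, and satisfies $|\tau|\leq C/\epsilon^2$. Define $A=E_*a$ and $\Theta=E_*\tau$ by summing over the sheets of $E$. The sums are finite because the supports lie in the compact set $\{r\leq\epsilon\}$. Thus $\Theta$ is a smooth closed 2--form on $M$, and $A$ is a smooth 1--form on $M\setminus L$ with $dA=-\Theta$.

A point of $L$ has exactly one preimage on the zero section. So if we use $E$ to identify a sufficiently thin neighborhood of the zero section with a neighborhood of $L$, then
\begin{equation}\label{eq:pole}
A-\frac1{2\pi}\psi\quad\text{extends smoothly over }L.
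\end{equation}

\begin{lem}\label{lem:sheets}
Let $k_\epsilon(x)$ be the number of points of $E^{-1}(x)$ with $r\leq\epsilon$, and let $B(x,s)$ be the closed ball of radius $s$ about $x$. Then
\[
k_\epsilon(x)\leq\frac{T}{2\epsilon}\,\mu_L\big(B(x,2\epsilon)\big),\qquad
|A(R)|\leq Ck_\epsilon,\qquad
|\Theta|\leq\frac{Ck_\epsilon}{\epsilon^2}.
\]
\end{lem}

\begin{proof}
Let $(y,v)$ be a preimage of $x$ with $|v|\leq\epsilon$. The arc $\varphi^{[-\epsilon,\epsilon]}(y)$ of $L$ is embedded, has length $2\epsilon$, and lies in $B(x,2\epsilon)$. If the arcs belonging to two different preimages met, then both preimages would lie in the domain of a single $F_e$. This is impossible since $F_e$ is injective, and the first inequality follows. The second follows from \eqref{eq:angular} and the third from the bound on $\tau$.
\end{proof}

\begin{lem}\label{lem:current}
For each smooth 1--form $\alpha$ on $M$,
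\[
\left|\int_M\alpha\wedge\Theta-\int_L\alpha\right|\leq C\epsilon T\|\alpha\|_{C^1}.
\]
If $L$ is null-homologous then $\Theta$ is exact.
\end{lem}

\begin{proof}
We have $\int_M\alpha\wedge\Theta=\int_NE^*\alpha\wedge\tau$. In a chart, $\tau$ is a multiple of the area form of the $z$--plane, so only the $dt$--component of $E^*\alpha$ contributes. On the support of $\tau$ this component differs from $\alpha(R)(\varphi^t(y))$ by at most $C\epsilon\|\alpha\|_{C^1}$. This proves the estimate. Since $\tau$ is a Thom form for $N$, the form $\Theta$ is Poincar\'e dual to $[L]$.
\end{proof}

\subsection{The fibration}
Let $L_n$ be as in Theorem~\ref{thm:criterion} and write $T_n=T(L_n)$.

\begin{claim}\label{claim:scale}
There are $\epsilon_n\to0$ such that, for large $n$, the link $L_n$ satisfies $k_{\epsilon_n}\leq C\epsilon_n^2T_n$ everywhere on $M$.
\end{claim}

\begin{proof}
Choose $C_0$ so that $\mu_\lambda(B(x,3\epsilon))<C_0\epsilon^3$ for all $x$ and all $\epsilon\leq\delta$. Fix $\epsilon$ and a finite $\epsilon$--dense subset $\{x_i\}$ of $M$. By weak convergence, $\mu_{L_n}(B(x_i,3\epsilon))<C_0\epsilon^3$ for all $i$ once $n$ is large. Every ball $B(x,2\epsilon)$ lies in one of these balls. So Lemma~\ref{lem:sheets} gives $k_\epsilon\leq C_0\epsilon^2T_n/2$ for all large $n$. Now let $\epsilon_n$ tend to $0$ slowly enough.
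\end{proof}

Since $k_{\epsilon_n}\geq1$ on $L_n$, the claim shows that $T_n\to\infty$. Let $A_n$ and $\Theta_n$ be the forms associated to $L_n$ and $\epsilon_n$.

\begin{claim}\label{claim:primitive}
There are smooth 1--forms $b_n$ on $M$ such that $db_n=\Theta_n/T_n$ and $b_n\to\lambda/V$ uniformly.
\end{claim}

\begin{proof}
The forms $\sigma_n=\Theta_n/T_n$ are exact by Lemma~\ref{lem:current}. They are bounded in $L^\infty$ by Lemma~\ref{lem:sheets} and Claim~\ref{claim:scale}. For every smooth 1--form $\alpha$, Lemma~\ref{lem:current} gives
\[
\lim_{n\to\infty}\int_M\alpha\wedge\sigma_n=\int_M\alpha(R)\,d\mu_\lambda=\frac1V\int_M\alpha\wedge d\lambda.
\]
So $\sigma_n\to d\lambda/V$ weakly in $L^4$.

Let $P$ be the Green operator of the Hodge Laplacian followed by $d^*$. Then $dP\sigma=\sigma$ for exact $\sigma$. The operator $P$ is bounded from $L^4$ to $W^{1,4}$, and in dimension three $W^{1,4}$ embeds compactly in $C^0$. Thus $P\sigma_n\to P(d\lambda)/V$ uniformly. The form $\lambda-P(d\lambda)$ is closed, so we may take $b_n=P\sigma_n+(\lambda-P(d\lambda))/V$.
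\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We proceed in three steps.

\smallskip
\noindent
{\bf Step I} --- {\em Construct $\pi_n$.}
The form $A_n+T_nb_n$ is closed on $M\setminus L_n$. By \eqref{eq:pole} its integral over each meridian of $L_n$ is $1$. Since $L_n$ is null-homologous, a Seifert surface defines an integral class in $H^1(M\setminus L_n)$ that is also $1$ on each meridian. The difference of the two classes vanishes on meridians, so it comes from $H^1(M;\R)$.

Fix once and for all a $C^0$ bounded family of smooth closed 1--forms on $M$ that represents every class in $H^1(M;\R)$ modulo integral classes. We can choose $h_n$ in this family so that
\[
\beta_n=A_n+T_nb_n-h_n
\]
has integer periods. Then $\beta_n=d\pi_n$ for a map $\pi_n\colon M\setminus L_n\to\R/\Z$. By Lemma~\ref{lem:sheets} and Claim~\ref{claim:scale} we have $|A_n(R)|\leq C\epsilon_n^2T_n$. Together with Claim~\ref{claim:primitive} this gives
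\begin{equation}\label{eq:rate}
\frac{\beta_n(R)}{T_n}\longrightarrow\frac1V\quad\text{uniformly on }M\setminus L_n.
\end{equation}
In particular $\pi_n$ is a submersion when $n$ is large.

\smallskip
\noindent
{\bf Step II} --- {\em Check the local model at the binding.}
Let $\gamma$ be a component of $L_n$. A unitary trivialization of $\xi|_\gamma$ and the map $E$ give coordinates $(t,z)$ on a thin neighborhood of $\gamma$. The form $\psi-d\arg z$ is pulled back from $\gamma$. So by \eqref{eq:pole} the closed form $\beta_n-\frac1{2\pi}d\arg z$ extends smoothly over $\gamma$. Its periods are integers, and thus there is a smooth circle valued function $\kappa$ near $\gamma$ with $\pi_n=\frac1{2\pi}\arg(\kappa z)$. The functions $(t,\kappa z)$ are positively oriented coordinates near $\gamma$, and in them $\pi_n$ has the required form.

Outside standard neighborhoods of its binding, $\pi_n$ is a submersion on a compact manifold and on its boundary, so it is a fibration. Hence $(L_n,\pi_n)$ is an open book. By \eqref{eq:rate} it supports $\lambda$ uniformly.

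\smallskip
\noindent
{\bf Step III} --- {\em Compute the Euler characteristic.}
The form $\psi$ is the restriction of the connection form on the unit circle bundle of $\xi$. Let $\Omega$ be the 2--form on $M$ whose pullback is the exterior derivative of this connection form. Projection along $R$ identifies the tangent bundle of the interior of a page $S_n$ with $\xi$, preserving orientations. As we approach the boundary, the inward normal is carried to a field that converges to the radial unit section $w$ of $\xi|_{L_n}$ along which the page meets $L_n$. The Poincar\'e--Hopf and Stokes theorems give
\[
2\pi\chi(S_n)=\int_{L_n}w^*\psi-\int_{S_n}\Omega.
\]

Near $L_n$ write $\beta_n=\frac1{2\pi}\psi+c_n$ with $c_n$ smooth. As $\beta_n$ vanishes on the page, the first integral equals $-2\pi\int_{L_n}c_n$. By \eqref{eq:angular} and \eqref{eq:rate} we have $c_n(R)=T_n/V+o(T_n)$ uniformly on $L_n$. So the first integral is $-2\pi T_n^2/V+o(T_n^2)$. This expression for it does not depend on the page, and so neither does the second integral. Averaging over the pages we get
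\[
\left|\int_{S_n}\Omega\right|=\left|\int_M\beta_n\wedge\Omega\right|\leq C\|\beta_n\|_{L^1}=O(T_n),
\]
where we have used $\|A_n\|_{L^1}\leq C\epsilon_nT_n$. This completes the proof.
\end{proof}

\begin{rem}\label{rem:nbhd}
The weak topology on probability measures is metrizable, so the theorem can be restated as follows. For each $\epsilon>0$ there is a weak neighborhood of $\mu_\lambda$ such that every null-homologous Reeb link $L$ with $\mu_L$ in this neighborhood is the binding of an open book that supports $\lambda$ uniformly, has $T(L)>1/\epsilon$, and has a page $S_L$ with $|V\chi(S_L)/T(L)^2+1|<\epsilon$.
\end{rem}

\section{Homology classes of closed orbits}\label{sec:homology}

The goal of this section is the following result.

\begin{prop}\label{prop:cone}
Suppose $\lambda$ satisfies {\rm (G1)--(G5)}. If a closed 1--form $\eta$ has non-negative integral over every closed orbit, then it has zero integral over every closed orbit.
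\end{prop}

Notice that this does not follow from \eqref{eq:flux} and (G2) alone, since the orbits approximating $\mu_\lambda$ could all have positive integrals that are small compared to their periods. We will show that one orbit with positive integral forces the others to gain a definite amount each time they pass near it.

\subsection{The set-up}
Assume for a contradiction that $\eta$ is non-negative on all closed orbits and positive on a closed orbit $\gamma$. A closed orbit in a thin neighborhood of $\gamma$ is homologous to a positive multiple of $\gamma$, so by (G5) we may assume $\gamma$ is hyperbolic. By (G4) and Lemma~\ref{lem:shadow} we may replace $\gamma$ by $\gamma(n)$ for a large $n$. This still has positive integral, and it is not one of the finitely many boundary orbits of the Birkhoff section.

Let $S$ be the interior of the section and $f\colon S\to S$ the first return map. For $x\in S$ and $m\geq0$ let $I_m(x)$ be the integral of $\eta$ along the orbit segment from $x$ to $f^m(x)$. Then $I_{m+n}(x)=I_m(x)+I_n(f^m(x))$. If $c$ is a path in $S$ from $x$ to $y$, then since $\eta$ is closed
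\begin{equation}\label{eq:stokes}
I_m(y)-I_m(x)=\int_{f^m(c)}\eta-\int_c\eta.
\end{equation}

Let $p$ be a point of $\gamma\cap S$ and let $k$ be its period under $f$. Thus $I_k(p)=\int_\gamma\eta>0$. By (G4), each of the four branches at $p$ crosses an invariant manifold of some point of the orbit of $p$ transversely. Applying powers of $f$ produces a heteroclinic cycle, and the inclination lemma \cite{KH} then shows that each branch contains a transverse homoclinic point of $p$ itself. By the same lemma, arcs of $W^s(p)$ accumulate on the local stable manifold from both sides, and likewise for $W^u(p)$.

We can therefore find a rectangle $Q\subset S$ with smooth coordinates $(u,v)\in[-3,3]^2$ such that $p=(0,0)$, the vertical segments $u=\pm2,\pm3$ lie in $W^s(p)$, and the horizontal segments $v=\pm2,\pm3$ lie in $W^u(p)$. Set
\[
D=(-1,1)^2,\qquad B_+=[-3,3]\times[1,3],\qquad B_-=[-3,3]\times[-3,-1].
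\]
We say that a path \dfn{crosses} one of the bands $B_\pm$ if it lies in the band and joins its two vertical sides.

\subsection{A uniform closing lemma}
We need to close up orbit segments from $D$ to $D$ at a cost that does not depend on the segment. We begin with two lemmas. The first is a fixed point principle of Papini and Zanolin \cite{PZ}, whose short proof we recall.

\begin{lem}\label{lem:fixed}
Let $B$ be one of the bands, $K\subset B$ a compact set and $\Psi\colon K\to B$ a continuous map. Suppose that every path crossing $B$ has a subpath in $K$ whose image under $\Psi$ crosses $B$. Then $\Psi$ has a fixed point.
\end{lem}

\begin{proof}
By the intermediate value theorem, the compact set $\{y\in K\mid u(\Psi(y))=u(y)\}$ meets every path crossing $B$. So it contains a connected set that joins the top of $B$ to the bottom. On this set $v(\Psi(y))-v(y)$ is non-positive at the top and non-negative at the bottom, and thus vanishes somewhere.
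\end{proof}

\begin{lem}\label{lem:stretch}
There is an $n\geq 1$ with the following property. For each of the two bands, every path in $Q$ from $\{|u|\leq1\}$ to $\{|u|=3\}$ has a subpath whose image under $f^n$ crosses that band.
\end{lem}

\begin{proof}
Let $g=f^{2k}$. Choose continuous coordinates $(s,s')\in[-1,1]^2$ near $p$ in which $g(s,s')=(\Lambda s,\Lambda^{-1}s')$ with $\Lambda>1$.

Choose $n_1$ so that $g^{n_1}$ maps the two stable segments $u=\pm2$ into $\{s=0,\ |s'|<1\}$. Each of these segments has a thin vertical strip about it in $Q$ that $g^{n_1}$ maps into the chart, with the two vertical sides of the strip going into $\{s\geq d\}$ and $\{s\leq-d\}$ for some $d>0$. A path as in the statement passes through one of these strips from side to side. So whenever $\Lambda^{-n_2}\leq d$, it has a subpath whose image under $g^{n_1+n_2}$ runs from $s=-1$ to $s=1$ inside the box $\{|s|\leq1,\ |s'|\leq\Lambda^{-n_2}\}$.

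Choose $n_3$ so that $g^{-n_3}$ maps the two unstable segments $v=\pm2$ into $\{|s|<1,\ s'=0\}$. The vertical sides of $g^{-n_3}(B_\pm)$ cross the local unstable manifold transversely at the ends of these images. So if $n_2$ is large enough, every path through the box from $s=-1$ to $s=1$ contains a subpath in $g^{-n_3}(B_\pm)$ joining these two sides. Take $n=2k(n_1+n_2+n_3)$.
\end{proof}

\begin{lem}\label{lem:closing}
There is a constant $C_*\geq0$ such that $I_m(x)\geq-C_*$ whenever $m\geq0$ and both $x$ and $f^m(x)$ lie in $D$.
\end{lem}

\begin{proof}
We first fix some constants. The form $\eta$ is exact on $Q$, so there is a $C_1$ that bounds the absolute value of its integral along every path in $Q$. The forward orbits of the vertical sides of $Q$ converge uniformly to the orbit of $p$, and $I_k>0$ near $p$. The same holds for the backward orbits of the horizontal sides. So there is a $C_2\geq0$ such that $I_m(y)\geq-C_2$ for all $m\geq 0$ whenever $y$ lies on a vertical side of $Q$ or $f^m(y)$ lies on a horizontal side. Let $C_3=\max_Q|I_n|$, where $n$ is given by Lemma~\ref{lem:stretch}. Set $C_*=2C_1+C_2+C_3$.

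Suppose that $x$ and $f^m(x)$ lie in $D$ and $I_m(x)<-C_*$. We will find a closed orbit on which $\eta$ is negative.

Identify $Q$ with one of its lifts to the universal cover of the component of $S$ containing it. Let $F$ be the lift of $f^m$ with $F(x)\in Q$, and set $Z=Q\cap F^{-1}(Q)$. If $y\in Z$ and $c$ is a path in $Q$ from $x$ to $y$, then $F(c)$ has both endpoints in $Q$ and so is homotopic to a path in $Q$. By \eqref{eq:stokes},
\begin{equation}\label{eq:negative}
I_m(y)\leq I_m(x)+2C_1<-C_2-C_3\qquad\text{for all }y\in Z.
\end{equation}
From the choice of $C_2$ we conclude that
\begin{enumerate}
\item[(a)] $Z$ is disjoint from the vertical sides of $Q$, and
\item[(b)] $F(Z)$ is disjoint from the horizontal sides of $Q$.
\end{enumerate}

Let $J$ be the vertical segment of $Q$ through $F(x)$. The arc $F^{-1}(J)$ contains $x$, and by (b) its endpoints lie outside $Q$. Follow it from $x$ until it first meets $\partial Q$. The part we have traversed lies in $Z$, so by (a) it ends on a horizontal side. It therefore runs through one of the two bands from one horizontal side of that band to the other. Call this band $B$.

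Any path $c$ crossing $B$ must then meet $F^{-1}(J)$ at some point $y$. Notice that $F(y)\in J\subset\{|u|\leq1\}$. The endpoints of $c$ lie on vertical sides of $Q$, so by (a) their images lie outside $Q$. Follow $c$ from $y$ until its image under $F$ first meets $\partial Q$. By (b) this happens on a vertical side. So $c$ has a subpath in $Z$ whose image under $f^m$ is a path in $Q$ from $\{|u|\leq1\}$ to $\{|u|=3\}$. By Lemma~\ref{lem:stretch} a further subpath has image under $f^{m+n}$ crossing $B$.

We may now apply Lemma~\ref{lem:fixed} to $f^{m+n}$ on the compact set
\[
K=\{y\in B\cap Z\mid f^{m+n}(y)\in B\}.
\]
We obtain $y\in Z$ with $f^{m+n}(y)=y$. By \eqref{eq:negative},
\[
I_{m+n}(y)=I_m(y)+I_n(f^m(y))<-C_2\leq0.
\]
So $\eta$ is negative on the closed orbit through $y$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Choose a multiple $l$ of $k$ with $I_l(p)>C_*+1$. Choose an open neighborhood $D'\subset D$ of $p$ such that $f^l(D')\subset D$ and $I_l>C_*+1$ on $D'$. We claim that every simple closed orbit $\sigma$ satisfies
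\begin{equation}\label{eq:visits}
\int_\sigma\eta\geq\frac{\#(\sigma\cap D')}{l}.
\end{equation}
Let $r=\#(\sigma\cap D')$. If $r=0$ this is our assumption on $\eta$. Otherwise go around $\sigma$ a large number $N$ of times. Among the $Nr$ visits to $D'$ we can greedily select at least $Nr/l$ that are at least $l$ iterates apart. The $l$ iterates following a selected visit contribute more than $C_*+1$ to the integral of $\eta$. The remaining segment up to the next selected visit starts and ends in $D$, so by Lemma~\ref{lem:closing} it contributes at least $-C_*$. The segments at the very beginning and end have length bounded independently of $N$. Thus $N\int_\sigma\eta\geq Nr/l-O(1)$, and \eqref{eq:visits} follows.

Choose a continuous function $\vartheta\geq0$, not identically zero, that is supported in a short flow box about $p$ with base in $D'$ and has integral at most $1$ along each orbit segment through the box. Then \eqref{eq:visits} gives $l\int\eta(R)\,d\mu_\sigma\geq\int\vartheta\,d\mu_\sigma$ for every closed orbit $\sigma$. By (G2) the same inequality holds for $\mu_\lambda$. Its right hand side is then positive, while its left hand side is zero by \eqref{eq:flux}. This contradiction completes the proof.
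\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $H\subset H_1(M;\Z)$ be the subgroup generated by the classes of hyperbolic closed orbits. We first find a weighted approximation of $\mu_\lambda$ that is null-homologous, and then we remove the weights.

\begin{lem}\label{lem:weights}
Suppose $\lambda$ satisfies {\rm (G1)--(G5)} and let $\mathcal N$ be a weakly open neighborhood of $\mu_\lambda$. There are distinct simple hyperbolic closed orbits $\gamma_1,\ldots,\gamma_m$ and positive integers $q_1,\ldots,q_m$ such that
\begin{enumerate}
\item the classes $[\gamma_j]$ generate $H$,
\item $\sum q_j[\gamma_j]=0$ in $H_1(M;\Z)$, and
\item the measure $\sum q_jT(\gamma_j)\mu_{\gamma_j}\big/\sum q_jT(\gamma_j)$ lies in $\mathcal N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be an elliptic orbit. A closed orbit in a thin neighborhood of $\gamma$ is homologous to a positive multiple of $\gamma$. Its measure is close to $\mu_\gamma$, because $\mu_\gamma$ is the only invariant probability measure on $\gamma$. So (G5) has two consequences. First, (G2) remains true if we use only hyperbolic orbits. Second, the classes of all closed orbits and the classes of hyperbolic ones generate the same convex cone in $H_1(M;\R)$.

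Let $W$ be the linear span of this cone. If the cone were not all of $W$, there would be a non-zero linear functional on $W$ that is non-negative on it. Such a functional is represented by a closed 1--form, so Proposition~\ref{prop:cone} rules this out. Hence there is a finite set $\mathcal D$ of hyperbolic orbits whose classes generate $H$ as a group and $W$ as a convex cone. Every small vector in $W$ is then a combination of these classes with small, strictly positive coefficients.

Take a convex combination $\sum w_i\mu_{\sigma_i}$, with the $\sigma_i$ hyperbolic, that is very close to $\mu_\lambda$. The class $\sum w_i[\sigma_i]/T(\sigma_i)$ lies in $W$, and it is small by \eqref{eq:flux}. We can cancel it by adding the orbits of $\mathcal D$ with small positive weights. This gives orbits $\gamma_1,\ldots,\gamma_m$ that include $\mathcal D$, and positive real numbers $q_j$ for which (3) holds and $\sum q_j[\gamma_j]=0$ in $H_1(M;\R)$. The last condition defines a rational subspace of $\R^m$, so we may take the $q_j$ to be rational. Multiplying them by a suitable positive integer makes them integers and gives (2), without changing the measure in (3).
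\end{proof}

\begin{prop}\label{prop:links}
If $\lambda$ satisfies {\rm (G1)--(G5)}, then every weak neighborhood $\mathcal N$ of $\mu_\lambda$ contains $\mu_L$ for some null-homologous Reeb link $L$.
\end{prop}

\begin{proof}
We may assume $\mathcal N$ is open. Let $\gamma_j$ and $q_j$ be as in Lemma~\ref{lem:weights}. By (G4) we can apply Lemma~\ref{lem:shadow} to each $\gamma_j$ separately. For large $n$ we obtain simple hyperbolic orbits $\gamma_j(n)$ in the classes $n[\gamma_j]+h_j$. Notice that $h_j=[\gamma_j(n)]-n[\gamma_j]$ lies in $H$. So there are integers $k_j$ with
\[
\sum h_j+\sum k_j[\gamma_j]=0.
\]
For large $N$ set
\[
L_N=\bigcup_{j=1}^m\gamma_j(Nq_j+k_j).
\]
As $N\to\infty$ the measure of the $j$th orbit tends to $\mu_{\gamma_j}$. So the orbits in this union are eventually distinct, and $L_N$ is a Reeb link. Its class is
\[
N\sum q_j[\gamma_j]+\sum k_j[\gamma_j]+\sum h_j=0.
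\]
Finally, by Lemma~\ref{lem:shadow} the measures $\mu_{L_N}$ converge to the measure in item (3) of Lemma~\ref{lem:weights}, which lies in $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:generic} and the Baire category theorem, the forms satisfying (G1)--(G5) are dense among the contact forms for $\xi$. Let $\lambda$ be one of them. By Proposition~\ref{prop:links} and Theorem~\ref{thm:criterion} it is uniformly supported by an open book. The binding is nondegenerate by (G1). So by Lemma~\ref{lem:open} all forms in a neighborhood of $\lambda$ are uniformly supported by open books. The union of these neighborhoods is the required open and dense set.
\end{proof}

\section{Applications}\label{sec:applications}

In this section we prove the two theorems about Anosov flows stated in the introduction.

\subsection{Connected bindings}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
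An Anosov Reeb flow preserves volume and is therefore transitive. All of its closed orbits are hyperbolic, so (G1) and (G5) hold. Property (G2) holds because the measures of closed orbits are dense among invariant probability measures \cite{Sigmund}, and (G3) is Fried's theorem \cite{Fried}. Closed orbits are dense, and any two of them are joined by transverse connecting orbits. Using a closed orbit that passes close to a given branch, the local product structure and the inclination lemma give (G4).

So Lemma~\ref{lem:weights} applies to any weakly open neighborhood $\mathcal N$ of $\mu_\lambda$. This time we apply Lemma~\ref{lem:shadow} to the whole cycle $\gamma_1,\ldots,\gamma_m$. The resulting class $h$ lies in $H$, so we can write $h+\sum k_j[\gamma_j]=0$. For large $N$ the single simple orbit
\[
\gamma(Nq_1+k_1,\ldots,Nq_m+k_m)
\]
is null-homologous and its measure lies in $\mathcal N$. By Remark~\ref{rem:nbhd}, if $\mathcal N$ is small enough then this orbit is the binding of a supporting open book.
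\end{proof}

\subsection{Closed geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:geodesic}]
Let $\lambda$ be the Liouville form on $T^1\Sigma$. Its Reeb flow is the geodesic flow. This flow has topological entropy $1$, its unique measure of maximal entropy is $\mu_\lambda$, and
\[
V=2\pi\operatorname{area}(\Sigma)=8\pi^2(g-1).
\]

We use two counting results. By Kifer's large deviation theorem \cite{Kifer}, for each weak neighborhood $\mathcal N$ of $\mu_\lambda$ there is a $c>0$ such that only $O(e^{(1-c)\ell})$ closed orbits of period at most $\ell$ have measure outside $\mathcal N$. By the orbit count of Sharp \cite{Sharp}, the number of null-homologous simple closed orbits of period at most $\ell$ is asymptotic to a positive constant times $e^\ell/\ell^{g+1}$. So the proportion of the latter orbits whose measure lies in $\mathcal N$ tends to $1$.

Now take $\mathcal N$ small, as in Remark~\ref{rem:nbhd}. Each of these orbits is then the binding of a supporting open book. Its period $T$ is the length of the geodesic and is as large as we like, and the ratio of $-\chi=2G-1$ to $T^2/V$ is as close to $1$ as we like. Since $2V=16\pi^2(g-1)$, this is the stated estimate for $G$.
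\end{proof}

\end{document}
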